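\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ov}{\mathcal O_v}
\newcommand{\sB}{\mathscr B}
\newcommand{\fM}{\mathfrak M}
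\newcommand{\bn}{\mathbf n}
\newcommand{\by}{\mathbf y}
\newcommand{\be}{\mathbf e}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{On Campana points and Brauer classes on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a semisimple group over a number field and $H$ a connected subgroup lying in no proper parabolic. For equivariant compactifications of $G/H$ we prove the asymptotic law for Campana points predicted by Pieropan, Smeets, Tanimoto and V\'arilly-Alvarado, and we solve Serre's problem of counting the points at which given invariant Brauer classes vanish. Both follow from a determination of the local density of the rational points in the adelic space.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

We solve two counting problems on homogeneous spaces. Throughout, $k$ is a number field, $G$ is a connected semisimple $k$-group, and $U=G/H$, where $H\neq G$ is a connected $k$-subgroup which is \emph{irreducible}: over $\bar k$ it lies in no proper parabolic subgroup. Equivalently, $H$ is semisimple and has finite centralizer. Examples are the semisimple groups themselves, the symmetric spaces with connected semisimple stabilizer, and the quotients of $\PGL_r$ by connected subgroups acting irreducibly. In general $U$ is not spherical, and $G(k)$ has infinitely many orbits on $U(k)$.

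By a \emph{compactification} we mean a smooth projective $G$-variety $X$ having $U$ as a dense orbit. It is \emph{snc} if the boundary is a normal crossings divisor whose $k$-irreducible components $D_\alpha$, $\alpha\in I$, are smooth. Heights come from adelic metrics, taken to be locally constant at the finite places.

The first problem concerns Campana points, which lie between the rational and the integral points. Let $X$ be snc, choose integers $m_\alpha\geq1$, and put $\Delta=\sum(1-1/m_\alpha)D_\alpha$. Fix a finite set $S_0$ of places, containing the infinite ones, and a regular flat proper model of $X$ over the $S_0$-integers. A point of $U(k)$ is a \emph{Campana point} if, for every $v\notin S_0$ and every $\alpha$, its intersection multiplicity at $v$ with the closure of $D_\alpha$ is either $0$ or at least $m_\alpha$. For a big line bundle $L$ let
\[a_L=\inf\{t: tL+K_X+\Delta\ \text{lies in the effective cone}\},\]
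and let $b_L$ be the codimension of the smallest face of that cone containing the \emph{adjoint class} $a_LL+K_X+\Delta$. For log Fano pairs, Pieropan, Smeets, Tanimoto and V\'arilly-Alvarado \cite{PSTV} conjectured that, outside a thin set, the number of Campana points of height at most $B$ is asymptotic to a multiple of $B^{a_L}(\log B)^{b_L-1}$.

They proved this for compactifications of vector groups. Other known cases include certain hyperplane arrangements \cite{BY}, split toric varieties \cite{PS}, the Heisenberg group \cite{Xiao} and, closest to us, the wonderful compactifications of adjoint groups, treated spectrally by Chow, Loughran, Takloo-Bighash and Tanimoto \cite{CLTT}. For more general quotients $G/H$ the known results concern rational points. Gorodnik and Oh \cite{GO} counted these when $H$ is maximal and there are finitely many rational orbits. Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} have recently proved Manin's conjecture when $G$ is simply connected and $H$ is a connected reductive group with spherical derived group. They point out that their theorem gives only an upper bound for Campana points, and that the leading term needs a separate analysis.

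\begin{theorem}\label{thm:campana}
Let $X$ be any snc compactification of $U$, and let $\Ht$ be a height attached to any big line bundle $L$. If $U(k)$ contains a Campana point, then there is a constant $c>0$ such that
\[\#\{x\in U(k)\ \text{Campana}:\ \Ht(x)\leq B\}\sim c\,B^{a_L}(\log B)^{b_L-1},\quad\text{as}\quad B\to\infty.\]
\end{theorem}

\begin{remark}
No thin set other than the boundary has to be removed. When the adjoint class is rigid, for instance when $L=-(K_X+\Delta)$, the constant $c$ is the finite sum over Brauer classes in \eqref{eq:constant}. A sum of this kind is proposed in \cite{CLTT} in place of the constant of \cite{PSTV}, which is problematic in general \cite{Shute}. Otherwise $c$ is a convergent series of such sums.
\end{remark}

The proof allows other multiplicity conditions. Recall that a nonzero integer is $m$-full if each of its prime factors occurs with exponent at least $m$.

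\begin{corollary}\label{cor:full}
Let $r\geq3$ be odd and let $m\geq 2$. The number of primitive integral symmetric $r\times r$ matrices with entries in $[-B,B]$ and $m$-full determinant is asymptotic to $c\,B^{r(r-1)/2+r/m}$, with $c=c(r,m)>0$.
\end{corollary}

The second problem was raised by Serre \cite{Serre} in 1990. Given a finite subgroup $\sB\subset\Br U$, one asks for the number of points of bounded height in
\[U(k)_{\sB}=\{x\in U(k):\ b(x)=0\ \text{for all}\ b\in\sB\}.\]
For open subsets of projective space Serre obtained an upper bound by sieving, and asked whether it is sharp. The expected answer in general is described in \cite{Lou,LS,LRS}. Asymptotic formulas are known in several cases, among them diagonal conics \cite{Guo,LRS}, anisotropic tori \cite{Lou}, algebraic classes on wonderful compactifications of adjoint groups \cite{LTT}, and symbols in sufficiently many variables \cite{Sofos}. For the family of all plane conics over $\Q$, Hooley \cite{Hooley} proved the lower bound, and Gamburd, Ghosh, Sarnak and Whang \cite{GGSW} proved the asymptotic formula.

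Call $b\in\Br U$ \emph{invariant} if its pull-back to $G_{\bar k}$ vanishes, and write $\Br_GU$ for the group of such classes. It contains the algebraic classes and the classes of equivariant families of Severi--Brauer varieties. If $\pi_1(G)$ is cyclic, then $\Br G_{\bar k}=0$ \cite{Iversen}, and every class is invariant.

\begin{theorem}\label{thm:serre}
Let $X$ be any compactification of $U$, and let $\Ht$ be an anticanonical height. Let $\sB\subset\Br_GU$ be a finite subgroup with $U(k)_\sB\neq\emptyset$. Then there is a constant $c>0$ such that
\[\#\{x\in U(k)_\sB:\ \Ht(x)\leq B\}\sim c\,\frac{B(\log B)^{\operatorname{rank}\Pic X-1}}{(\log B)^{\sum_D(1-1/|\partial_D\sB|)}},\quad\text{as}\quad B\to\infty.\]
Here $D$ runs over the boundary components and $\partial_D$ is the residue along $D$. The constant is given by \eqref{eq:constant}.
\end{theorem}

\begin{corollary}\label{cor:conics}
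Over every number field $k$, the number of smooth plane conics which have a $k$-point, and whose height in $\mathbb P^5(k)$ is at most $B$, is asymptotic to $c_kB^6/\sqrt{\log B}$, with $c_k>0$.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:serre} applies in the same way to the family $\PGL_{r+1}/\PGL_2$ of twisted rational normal curves of any degree $r\geq2$. Both theorems are cases of Theorem~\ref{thm:main}, which imposes the two kinds of condition together and allows any big line bundle.
\end{remark}

The proofs rest on three statements about the position of $U(k)$ in the adelic space $U(\A)$. For a bump function $f$ on $G(\A)$ of level $K$, let $S_f(u)$ be the density of the rational points near $u\in U(\A)$, smoothed by $f$ and measured against the Tamagawa measure $\tau$ (Definition~\ref{def:density}). We show that for \emph{every} $u$,
\begin{equation}\tag{\textbf A}
S_f(u)\ll_f1,
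\end{equation}
and that outside an explicit exceptional set $S_f(u)$ is close to
\begin{equation}\tag{\textbf B}
\delta_K(u)=\frac1{|\Pic U|}\sum_{b\in\Br_K}e^{2\pi i\langle b,u\rangle}.
\end{equation}
Here $\Br_K$ is a finite subgroup of $\Br_GU/\Br k$, and $\langle\ ,\ \rangle$ is the Brauer--Manin pairing. If $\Omega\subset U(\A)$ is cut out by our local conditions, we deduce in the rigid case that
\begin{equation}\tag{\textbf C}
\#\{x\in U(k)\cap\Omega:\ \Ht(x)\leq B\}\sim\int_{u\in\Omega,\ \Ht(u)\leq B}\delta_K(u)\,d\tau(u).
\end{equation}

The main difficulty is that $\Omega$ typically occupies a vanishing proportion of the height ball, so that equidistribution of the rational points in the whole ball gives no asymptotic for it. The statements {\bf(A)} and {\bf(B)} are pointwise, and can be integrated over $\Omega$ however sparse it is. What must be checked is that the exceptional set is negligible \emph{within $\Omega$}. A typical point of $\Omega$ meets each of the relevant boundary divisors at many primes, whereas an exceptional point avoids an open part of one of them at all large primes (Proposition~\ref{prop:negligible}).

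Localizing a count by the equidistribution of periodic orbits, and then summing over genera with a mass formula and an Euler product, is the method applied to isotropic ternary forms in \cite[Part~2]{GGSW}; see also \cite{EO,KW}. We use it adelically, with the unfolding of \cite{DRS,EM} and the equidistribution theorem of \cite{GO}. Comparisons with adelic integrals twisted by Brauer classes also appear in \cite{TTT}.

Section~\ref{sec:prelim} sets up the general theorem. The volumes are computed in Section~\ref{sec:volume}, along the lines of \cite{CLT,Lou}. Section~\ref{sec:mass} proves the mass formula behind {\bf(B)}; for simply connected $G$ it goes back to Borovoi and Rudnick \cite{BR}, and in terms of the Brauer group to Wei and Xu \cite{WX}. We prove {\bf(A)} and {\bf(B)} in Section~\ref{sec:density}. In Section~\ref{sec:count} we deduce {\bf(C)}, and reduce the general case to the rigid one by summing over the fibres of a map $U\to G/M$, as envisaged in \cite{BT}. The last two sections derive the results stated above. The theorems that we quote are collected in the Appendix.

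No sieve and no rate of equidistribution enters the argument, and accordingly we obtain no error terms. We do not treat stabilizers that are disconnected or that lie in a proper parabolic subgroup.

\section{Preliminaries for the proofs}\label{sec:prelim}

\begin{notation}
We write $e(t)=e^{2\pi it}$, and $q_v$ for the size of the residue field at a finite place $v$. For a connected semisimple $k$-group $M$, we denote by $\wt M$ its simply connected cover, by $M^+$ the image of $\wt M(\A)$ in $M(\A)$, and by $[M]$ the quotient $M(k)\backslash M(\A)$. Adelic groups carry their Tamagawa measures, and $\tau(M)=\vol[M]$, so that $\tau(\wt M)=1$. The base point of $U$ is $x_0$, the stabilizer of $y\in U$ is $H_y$, and $d=\dim U$. An invariant $d$-form $\omega\neq0$ on $U$ gives local measures $\tau_v=|\omega|_v$. The Tamagawa measure $\tau$ on $U(\A)$ is $|\operatorname{disc}k|^{-d/2}\prod_v\tau_v$. The orbits of $G(\A)$ on $U(\A)$ are open, because $H$ is connected.
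\end{notation}

Every connected subgroup $M$ containing $H$ is again irreducible, hence semisimple, and $G/M$ is affine. Moreover $H$ is irreducible in $M$, since a proper parabolic subgroup of $M$ lies in a proper parabolic subgroup of $G$. The group $N_G(H)/H$ is finite.

\subsection{The boundary}
Let $X$ be an snc compactification, and write $\operatorname{div}\omega=-\sum\kappa_\alpha D_\alpha$. Let $D_\alpha^\circ$ be the complement in $D_\alpha$ of the other components, and let $k_\alpha$ be its field of constants.

\begin{lemma}\label{lem:boundary}\
\begin{enumerate}
\item Let $0\neq\psi\in k[U]$, let $V$ be the $G$-module that it generates, and let $\iota_\psi:U\to V^*$ be the evaluation map. Then $\iota_\psi(U)$ is closed, and $\ord_{D_\alpha}\psi\leq0$ for all $\alpha$.
\item The $D_\alpha$ form a basis of $\Pic(X)_\Q$ and generate the effective cone.
\item $\kappa_\alpha\geq1$ for all $\alpha$.
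\end{enumerate}
\end{lemma}

\begin{proof}
(1) The image is the orbit of a nonzero $H$-fixed vector, so it is closed by Prop.~\ref{A:luna}. The valuation $\ord_{D_\alpha}$ is $G$-invariant. If it were positive on $\psi$, it would be positive on $V$, and $0$ would lie in the closure of this orbit.

(2) The first assertion holds because $k[U]^\times=k^\times$ and $\Pic U$ is finite (Prop.~\ref{A:sequence}). A positive multiple of any effective divisor has the form $\operatorname{div}\psi+\sum n_\alpha D_\alpha$ with $\psi\in k[U]$, and then $n_\alpha\geq-\ord_{D_\alpha}\psi\geq0$.

(3) The vector fields coming from the Lie algebra of $G$ are tangent to $D_\alpha$, so the wedge product of any $d$ of them vanishes on $D_\alpha$. Pairing a nonzero such product with $\omega$ gives a nonzero element of $k[U]$ of order at least $1-\kappa_\alpha$. Now apply (1).
\end{proof}

\subsection{Heights and Brauer classes}
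A big line bundle $L$ therefore has class $\sum\lambda_\alpha D_\alpha$ with all $\lambda_\alpha>0$. Choose a section $\sigma$ of some power $L^{N}$ with divisor $N\sum\lambda_\alpha D_\alpha$, and put $\Ht_v=\|\sigma\|_v^{-1/N}$. Then $\Ht=\prod_v\Ht_v$ extends the height to $U(\A)$, and is bounded away from zero. Since the $D_\alpha$ are $G$-stable, $\Ht_v(gu)/\Ht_v(u)$ extends to a positive continuous function on $G(k_v)\times X(k_v)$. This function is locally constant if $v$ is finite, and equals $1$ on $G(\Ov)\times X(k_v)$ for almost all $v$. As $X(k_v)$ is compact, $\Ht$ is invariant under a compact open subgroup of $G(\A_f)$, and
\begin{equation}\label{eq:round}
\Ht(gu)/\Ht(u)\to1\quad\text{uniformly in $u$, as $g\to1$ in $G(k_\infty)$.}
\end{equation}

Let $\Br_eG$ be the group of algebraic Brauer classes on $G$ that vanish at the identity. For $b\in\Br_GU$ let $\beta_b\in\Br_eG$ be the pull-back of $b-b(x_0)$.

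\begin{lemma}\label{lem:invariant}
Let $\rho:G\times U\to U$ be the action and $p_1,p_2$ the projections. Then $\rho^*b=p_1^*\beta_b+p_2^*b$. In particular $b(gu)=\beta_b(g)+b(u)$, and $\beta_b$ does not depend on the base point.
\end{lemma}

\begin{proof}
The difference of the two sides vanishes on $G\times G$, because $\beta_b$ is additive (Prop.~\ref{A:characters}). The $H$-torsor $G\times G\to G\times U$ is pulled back from $U$. By Prop.~\ref{A:sequence} the difference is therefore of the form $p_2^*b_1$. Restricting to $\{1\}\times U$ shows that $b_1=0$.
\end{proof}

We spread out $G$, $H$, $X$, the action and the boundary over a ring of $S$-integers. Statements made for almost all $v$ refer to these models. For such $v$ we have $U(\Ov)=G(\Ov)x_0$, and each $u\in U(k_v)$ has a reduction $\bar u$ and a vector $\bn_v(u)\in\Z_{\geq0}^I$ of intersection multiplicities with the $D_\alpha$. Let $\be_\alpha$ be the standard basis of $\Z^I$, and let $\partial_\alpha:\Br U\to H^1(D_\alpha^\circ,\Q/\Z)$ be the residue. For fixed $b$ and almost all $v$, the class $b$ vanishes on $U(\Ov)$, and the functoriality of residues \cite[\S3.7]{CTS} gives
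\begin{equation}\label{eq:residue}
\inv_vb(u)=m\cdot(\partial_\alpha b)(\operatorname{Frob}_{\bar u})\quad\text{if}\quad\bn_v(u)=m\be_\alpha,\ m\geq1.
\end{equation}

\subsection{Local conditions}
Put $y_\alpha(s)=s\lambda_\alpha-\kappa_\alpha+1$ and $\by(s)=(y_\alpha(s))_{\alpha\in I}$.

\begin{definition}[\emph{Admissible conditions}]\label{def:admissible}
Let $a$ be real, let $\fM\subset\Z_{\geq0}^I$ contain $0$, and let $\sB\subset\Br_GU$ be a finite subgroup. A family of nonempty sets $\Omega_v\subset U(k_v)$ is \emph{admissible}, of type $(a,\fM,\sB)$, if the following hold.
\begin{enumerate}
\item Each $\Omega_v$ is stable under an open subgroup of $G(k_v)$, and for almost all $v$
\[\Omega_v=\{u\in U(k_v):\ \bn_v(u)\in\fM,\ b(u)=0\ \text{for all}\ b\in\sB\}.\]
\item $y_\alpha(a)>0$ for all $\alpha$, and $\bn\cdot\by(a)\geq1$ for all nonzero $\bn\in\fM$.
\item The vectors $\bn\in\fM$ with $\bn\cdot\by(a)=1$ lie on the coordinate axes, and there is at least one. We write them as $m_\alpha\be_\alpha$, with $\alpha\in J\subset I$.
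\end{enumerate}
We then put $\Omega=U(\A)\cap\prod_v\Omega_v$ and
\[\theta=\sum_{\alpha\in J}\frac1{|m_\alpha\partial_\alpha\sB|},\qquad\Lambda(B)=B^a(\log B)^{\theta-1}.\]
The family is \emph{rigid} if every nonconstant $\psi\in k[U]$ has a pole along some $D_\alpha$ with $\alpha\in J$. For almost all $v$, a point $u\in\Omega_v$ is called \emph{tame} if $\bn_v(u)$ is $0$ or one of the vectors in (3).
\end{definition}

Note that $a>0$, by Lemma~\ref{lem:boundary}(3). By Lemma~\ref{lem:invariant}, $\Omega_v$ is stable under $G(\Ov)$ for almost all $v$. We fix a compact open subgroup $K\subset G(\A_f)$ that preserves both $\Omega$ and $\Ht$. For $b\in\Br_GU$ put $\langle b,u\rangle=\sum_v\inv_vb(u_v)$ and
\[Z(s,b)=\int_\Omega e(\langle b,u\rangle)\Ht(u)^{-s}\,d\tau(u).\]

\begin{theorem}\label{thm:main}
Let $\Omega$ be admissible, with $U(k)\cap\Omega\neq\emptyset$. Then there is a constant $c>0$ such that, as $B\to\infty$,
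\[N(B):=\#\{x\in U(k)\cap\Omega:\ \Ht(x)\leq B\}\sim c\,\Lambda(B).\]
If $\Omega$ is rigid, then
\begin{equation}\label{eq:constant}
c=\frac1{a\,\Gamma(\theta)\,|\Pic U|}\sum_{b\in\Br_GU/\Br k}\ \lim_{s\to a^+}(s-a)^\theta Z(s,b),
\end{equation}
and only finitely many terms of this sum are nonzero.
\end{theorem}

\section{Volume asymptotics}\label{sec:volume}

Up to the discriminant factor, $Z(s,b)$ is the product of the integrals
\[I_v(s,b)=\int_{\Omega_v}e(\inv_vb(u))\Ht_v(u)^{-s}\,d\tau_v(u).\]
For $\alpha\in J$ let $\mathcal X_\alpha(b)$ be the list, with multiplicity, of those classes $m_\alpha\partial_\alpha(b+b')$, $b'\in\sB$, that come from $H^1(k_\alpha,\Q/\Z)$. We regard them as Hecke characters of $k_\alpha$ of finite order.

\begin{lemma}\label{lem:local}
Fix $b\in\Br_GU$. There is $\eta>0$ such that all the $I_v(s,b)$ converge absolutely for $\Re s>a-\eta$. In this half-plane, and for almost all $v$, the integral of $\Ht_v^{-\Re s}$ over the points of $\Omega_v$ that are not tame is $O(q_v^{-1-\eta})$, and
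\[I_v(s,b)=1+\frac1{|\sB|}\sum_{\alpha\in J}\ \sum_{\chi\in\mathcal X_\alpha(b)}\ \sum_{\substack{w\mid v\\q_w=q_v}}\frac{\chi(w)}{q_v^{m_\alpha y_\alpha(s)}}+O(q_v^{-1-\eta}),\]
where $w$ runs over places of $k_\alpha$.
\end{lemma}

\begin{proof}
In local coordinates $t$ on $X(k_v)$ that include equations $t_\alpha$ for the boundary, the integrand is bounded by a multiple of $\prod|t_\alpha|_v^{\Re y_\alpha(s)-1}dt$. This gives the convergence, since $y_\alpha(a)>0$.

Now let $v$ be large, and write $q=q_v$. Suppose that $\bar u$ lies on exactly the $D_\alpha$ with $\alpha\in A$, and that $\bn$ has support $A$. The integral of $\Ht_v^{-s}$ over the points with reduction $\bar u$ and multiplicities $\bn$ is
\[q^{-(d-|A|)}(1-q^{-1})^{|A|}q^{-\bn\cdot\by(s)},\]
and there are $O(q^{d-|A|})$ such $\bar u$. Only finitely many $\bn$ satisfy $\bn\cdot\by(a)\leq2$. Hence the values $\bn\cdot\by(a)$ at points that are not tame exceed $1$ by a fixed amount. Summing over these $\bn$ gives the second assertion, for small $\eta$.

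The set $U(\Ov)$ contributes $q^{-d}|G(\mathbb F_q)|/|H(\mathbb F_q)|=1+O(q^{-2})$, as both groups are semisimple. We detect the vanishing of $\sB$ by orthogonality and use \eqref{eq:residue}. The points with $\bn_v(u)=m_\alpha\be_\alpha$ then contribute
\[\frac{1-q^{-1}}{q^{m_\alpha y_\alpha(s)}}\cdot\frac1{|\sB|}\sum_{b'\in\sB}\frac1{q^{d-1}}\sum_{\bar u\in D_\alpha^\circ(\mathbb F_q)}e\big(m_\alpha\partial_\alpha(b+b')(\operatorname{Frob}_{\bar u})\big).\]
The points $\bar u$ lie over the places $w\mid v$ with $q_w=q$. Apply the Lang--Weil estimates to $D_\alpha^\circ$ and to the twists of the cyclic cover defined by $m_\alpha\partial_\alpha(b+b')$. The innermost sum is $q^{d-1}\sum_w\chi(w)+O(q^{d-3/2})$ if this class is a character $\chi$ of $k_\alpha$, and is $O(q^{d-3/2})$ otherwise. The formula follows after decreasing $\eta$.
\end{proof}

Consequently $Z(s,b)$ converges absolutely for $\Re s>a$. It is the product of
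\[\prod_{\alpha\in J}\prod_{\chi\in\mathcal X_\alpha(b)}L\big(1+m_\alpha\lambda_\alpha(s-a),\chi\big)^{1/|\sB|}\]
and an Euler product that converges absolutely in a larger half-plane. Hecke $L$-functions have no zeros on the line of real part $1$, so
\begin{equation}\label{eq:singularity}
Z(s,b)=\frac{g_b(s)}{(s-a)^{\theta(b)}},\qquad\theta(b)=\sum_{\substack{\alpha\in J\\m_\alpha\partial_\alpha b\,\in\,m_\alpha\partial_\alpha\sB}}\frac1{|m_\alpha\partial_\alpha\sB|}\leq\theta,
\end{equation}
with $g_b$ holomorphic on $\Re s\geq a$. Each $\Omega_v$ is open and nonempty, so $I_v(a,0)>0$, and hence $g_0(a)>0$.

Let $\mu_B$ be the restriction of $\tau$ to $\{u\in\Omega:\Ht(u)\leq B\}$. Let $P_v$ be the probability measure on $\Omega_v$ proportional to $\Ht_v^{-a}\tau_v$. By Lemma~\ref{lem:local},
\begin{equation}\label{eq:tame}
P_v(U(\Ov))=1-O(q_v^{-1}),\qquad P_v(\text{tame points})=1-O(q_v^{-1-\eta}).
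\end{equation}

\begin{proposition}\label{prop:volume}
As $B\to\infty$, the following hold.
\begin{enumerate}
\item $\mu_B(\Omega)\sim c_0\Lambda(B)$, with $c_0>0$.
\item Let $W_v\subset\Omega_v$ be measurable sets that contain all the tame points for almost all $v$. Then $\mu_B(\prod_vW_v)/\mu_B(\Omega)\to\prod_vP_v(W_v)$.
\item Suppose that $\psi\in k[U]$ has a pole along $D_\alpha$ for some $\alpha\in J$. For any finite set $S$ of places containing the infinite ones,
\[\mu_B\{u:\ \psi(u_v)\in\Ov\ \text{for all}\ v\notin S\}=o(\Lambda(B)).\]
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from \eqref{eq:singularity} and the Tauberian theorem, Prop.~\ref{A:tauber}. In (2), replacing $\Omega_v$ by $W_v$ leaves the expansion in Lemma~\ref{lem:local} unchanged and multiplies $g_0(a)$ by $\prod_vP_v(W_v)$, so the same argument applies.

In (3), the function $1/\psi$ is regular and zero on a dense open subset of $D_\alpha^\circ$. For almost all $v$, a point with $\psi(u)\in\Ov$ does not reduce into this subset. Only $O(q_v^{d-2})$ points of $D_\alpha^\circ(\mathbb F_{q_v})$ remain, and so the term indexed by $\alpha$ in Lemma~\ref{lem:local} is absorbed in the error. The order of the singularity drops to $\theta-1/|m_\alpha\partial_\alpha\sB|$, and Prop.~\ref{A:tauber} applies with $\ell=0$.
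\end{proof}

\section{The mass formula}\label{sec:mass}

The group $G^+$ contains the commutator subgroup of $G(\A)$ and the identity component $G(k_\infty)^\circ$. Hence $G_K=G(k)G^+K$ is an open normal subgroup, and $C_K=G(\A)/G_K$ is abelian. It is finite because $[G]$ has finite volume. Each $\beta\in\Br_eG$ defines a character $\chi_\beta$ of $G(\A)$ (Prop.~\ref{A:characters}), and Lemma~\ref{lem:invariant} gives
\begin{equation}\label{eq:transform}
e(\langle b,gu\rangle)=\chi_{\beta_b}(g)\,e(\langle b,u\rangle).
\end{equation}

\begin{definition}\
\begin{enumerate}
\item $\Br_K$ is the group of $b\in\Br_GU/\Br k$ for which $\chi_{\beta_b}$ is trivial on $K$. It is finite, by Props.~\ref{A:sequence}--\ref{A:duality}. The function $\delta_K$ is defined by {\bf(B)}. It takes only the values $0$ and $|\Br_K|/|\Pic U|$.
\item The \emph{genus} of $u\in U(\A)$ is the set $U(k)\cap G(\A)u$, which may be empty. We let $\Cl(u)$ be a set of representatives for the $G(k)$-orbits in it. For $y$ in the genus, $g_y\in G(\A)$ denotes an element with $g_yu=y$.
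\item $\Phi$ is the function $\tau(G)^{-1}|C_K|\,\mathbf 1_{G_K}=\tau(G)^{-1}\sum_{\chi\in\widehat{C_K}}\chi$ on $[G]$.
\end{enumerate}
\end{definition}

\begin{proposition}[\emph{Mass formula}]\label{prop:mass}
For every $u\in U(\A)$,
\[\sum_{y\in\Cl(u)}\tau(H_y)\leq|\pi_1(H)|\qquad\text{and}\qquad\sum_{y\in\Cl(u)}\int_{[H_y]}\Phi(hg_y)\,dh=\delta_K(u).\]
\end{proposition}

\begin{proof}
We first show that the genus is nonempty when $\delta_K(u)\neq0$. In that case $b\mapsto e(\langle b,u\rangle)$ is a character of the quotient of $\Br_GU/\Br k$ by $\Br_K$. This quotient embeds in the character group of $K$ by $b\mapsto\chi_{\beta_b}|_K$. By Pontryagin duality there is $\kappa\in K$ with $e(\langle b,u\rangle)=\chi_{\beta_b}(\kappa)$ for all $b$. By \eqref{eq:transform}, $\kappa^{-1}u$ is orthogonal to $\Br_GU$, and Prop.~\ref{A:BD} gives a rational point in $G(\A)u$.

We may therefore assume that $x=gu$ is rational for some $g\in G(\A)$. We take $x$ as base point and write $H=H_x$. For $y$ in the genus, the transporter $T_y=\{t\in G:tx=y\}$ is an $H$-torsor with an adelic point $t_y$, and we may take $g_y=t_yg$. In the notation of Prop.~\ref{A:duality}, the map $y\mapsto T_y$ is a bijection from $\Cl(u)$ to the kernel of $\ker^1(H)\to\ker^1(G)$. The group $H_y$ is an inner form of $H$, so $\tau(H_y)=\tau(H)$. The first sum is thus at most
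\[|\ker^1(H)|\,\tau(H)=|\Pic H|\leq|\pi_1(H)|.\]

Let $R$ be the image of $\Br_\omega G$ in $\Br_\omega H$. By Prop.~\ref{A:duality}, the $T_y$ run through the characters of $\Br_\omega H$ that are trivial on $R$. Let $\mathcal E$ be the group of $\beta\in\Br_eG$ with $\chi_\beta|_K=1$. By Prop.~\ref{A:characters}, $\widehat{C_K}=\mathcal E/\Br_\omega G$. Also $\chi_\beta$ is trivial on $H_y(\A)=t_yH(\A)t_y^{-1}$ exactly when $\beta|_H\in\Br_\omega H$, and then $\chi_\beta(t_y)=e(\langle\beta|_H,T_y\rangle)$ by the definition of the pairing. So the second sum equals
\[\frac{\tau(H)}{\tau(G)\,|\Br_\omega G|}\sum_{\substack{\beta\in\mathcal E\\\beta|_H\in\Br_\omega H}}\chi_\beta(g)\sum_{y\in\Cl(u)}e(\langle\beta|_H,T_y\rangle).\]
The inner sum is $|\Br_\omega H|/|R|$ if $\beta|_H\in R$, and is $0$ otherwise. Put $\mathcal E_0=\{\beta\in\mathcal E:\beta|_H=0\}$. The surviving $\beta$ form the group $\mathcal E_0+\Br_\omega G$, in which $\mathcal E_0$ has index $|R|$. Since $\chi_\beta$ depends only on $\beta$ modulo $\Br_\omega G$, we obtain
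\[\frac{\tau(H)\,|\Br_\omega H|}{\tau(G)\,|\Br_\omega G|}\sum_{\beta\in\mathcal E_0}\chi_\beta(g)=\frac{|\Pic H|}{|\Pic G|}\sum_{\beta\in\mathcal E_0}\chi_\beta(g).\]
By Prop.~\ref{A:sequence}, the map $b\mapsto\beta_b$ from $\Br_K$ to $\mathcal E_0$ is onto, and its kernel has order $|\Pic H||\Pic U|/|\Pic G|$. As $gu$ is rational, \eqref{eq:transform} gives $\chi_{\beta_b}(g)=e(\langle-b,u\rangle)$. The last expression is therefore $\delta_K(u)$.
\end{proof}

\begin{proposition}[\emph{The main term}]\label{prop:mainterm}
Suppose that $U(k)\cap\Omega\neq\emptyset$. Then the number $c$ in \eqref{eq:constant} is a finite sum, it is positive, and $\int\delta_K\,d\mu_B\sim c\,\Lambda(B)$.
\end{proposition}

\begin{proof}
If $b\notin\Br_K$, then $Z(s,b)=0$, by \eqref{eq:transform} and the $K$-invariance of $\Omega$ and $\Ht$. Since $\delta_K\geq0$, we may apply Prop.~\ref{A:tauber} to $\sum_{b\in\Br_K}Z(s,b)$, using \eqref{eq:singularity}. This gives $\int\delta_K\,d\mu_B=(c+o(1))\Lambda(B)$.

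It remains to show that $c>0$. Only the classes $b\in\Br_K$ with $\theta(b)=\theta$ contribute. These form the subgroup $\Sigma$ defined by $m_\alpha\partial_\alpha b\in m_\alpha\partial_\alpha\sB$ for all $\alpha\in J$. Choose $x\in U(k)\cap\Omega$, and represent the elements of $\Sigma$ by classes vanishing at $x$. Let $W_v$ be the set of points of $\Omega_v$ at which they all vanish. It contains a neighbourhood of $x$. For almost all $v$ it contains all the tame points, by \eqref{eq:residue}. Hence $\prod_vP_v(W_v)>0$, by \eqref{eq:tame}.

For $b\in\Sigma$ we have $I_v(s,b)/I_v(s,0)=1+O(q_v^{-1-\eta})$, uniformly for real $s\geq a$. Put $P=\prod_vP_v$, a probability measure on $\prod_v\Omega_v$. For $P$-almost every $u$ we have $u_v\in W_v$ for almost all $v$, so that $\langle b,u\rangle$ is a finite sum. Therefore
\[\lim_{s\to a^+}\sum_{b\in\Sigma}\frac{Z(s,b)}{Z(s,0)}=\int\sum_{b\in\Sigma}e(\langle b,u\rangle)\,dP(u)\geq|\Sigma|\prod_vP_v(W_v)>0,\]
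because the integrand is nonnegative and equals $|\Sigma|$ on $\prod_vW_v$.
\end{proof}

\section{Local density of rational points}\label{sec:density}

Let $f=f_\infty\otimes\mathbf 1_K$, where $f_\infty\geq0$ is continuous with compact support in $G(k_\infty)^\circ$, and $\int f=1$. Put $F(g)=\sum_{\gamma\in G(k)}f(\gamma g)$. This is a continuous function of compact support on $[G]$, invariant under $K$ on the right.

\begin{definition}\label{def:density}
The \emph{local density} of $U(k)$ at $u\in U(\A)$ is
\[S_f(u)=\sum_{y\in U(k)\cap G(\A)u}\int_{H_y(\A)}f(hg_y)\,dh.\]
\end{definition}

For $y\in U(k)$, the map $g\mapsto g^{-1}y$ identifies $H_y(\A)\backslash G(\A)$ with an open orbit in $U(\A)$, compatibly with the three Tamagawa measures \cite[\S2.4]{Weil}. Hence, for measurable $\phi\geq0$,
\begin{equation}\label{eq:smooth}
\int_{U(\A)}\phi(u)S_f(u)\,d\tau(u)=\sum_{y\in U(k)}\int_{G(\A)}f(g)\phi(g^{-1}y)\,dg.
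\end{equation}
On the other hand, collecting the points $\gamma y$ with $\gamma\in G(k)/H_y(k)$ gives
\begin{equation}\label{eq:unfold}
S_f(u)=\sum_{y\in\Cl(u)}\int_{[H_y]}F(hg_y)\,dh.
\end{equation}

\begin{proposition}[\emph{Domination}]\label{prop:domination}
For all $u\in U(\A)$ we have $S_f(u)\leq|\pi_1(H)|\sup F$.
\end{proposition}

\begin{proof}
Combine \eqref{eq:unfold} with the first part of Prop.~\ref{prop:mass}.
\end{proof}

For a proper connected $k$-subgroup $M$ of $G$, put $Z_M=\{y\in U(k):H_y\subset M\}$. We call a subset of $U(\A)$ \emph{exceptional} if it is a finite union of sets $C\cdot Z_M$, with $C\subset G(\A)$ compact.

\begin{proposition}[\emph{Pointwise convergence}]\label{prop:pointwise}
For almost every place $v$ and every $\varepsilon>0$, there is an exceptional set $E$ such that
\[|S_f(u)-\delta_K(u)|\leq\varepsilon\quad\text{whenever}\quad u_v\in U(\Ov)\ \text{and}\ u\notin E.\]
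\end{proposition}

\begin{proof}
We omit covering maps from the notation. If $M$ is connected and semisimple, and $\phi$ is bounded and continuous on $[M]$, then
\begin{equation}\label{eq:average}
\int_{[M]}\phi(h)\,dh=\int_{[M]}\int_{[\wt M]}\phi(\tilde hh)\,d\tilde h\,dh.
\end{equation}
Indeed, the inner integral is left $M(k)$-invariant, since $M(k)$ acts on $[\wt M]$ by conjugation. The right side then defines an $M(\A)$-invariant measure of mass $\tau(M)$.

The function $g\mapsto\int_{[\wt G]}F(hg)\,dh$ is invariant under $G(k)G^+$ on the left and under $K$ on the right. It vanishes off $G_K$, and its integral is $1$ by \eqref{eq:average}. It is therefore equal to $\Phi$. For $y\in U(k)$ put
\[\Pi(y,g)=\int_{[\wt H_y]}F(hg)\,dh.\]
By \eqref{eq:unfold}, \eqref{eq:average} and Prop.~\ref{prop:mass},
\begin{equation}\label{eq:difference}
S_f(u)-\delta_K(u)=\sum_{y\in\Cl(u)}\int_{[H_y]}\big(\Pi(y,hg_y)-\Phi(hg_y)\big)\,dh.
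\end{equation}

Let $v$ be such that $H$ is quasi-split over $k_v$ and $U(\Ov)=G(\Ov)x_0$, and suppose that the assertion fails. There are only countably many $M$, and $G(\A)$ has an exhaustion by a sequence of compact sets. So there is a sequence $u_i$, integral at $v$, which eventually leaves every exceptional set and has $|S_f(u_i)-\delta_K(u_i)|>\varepsilon$. By \eqref{eq:difference} and the bound for the mass, there are $g_i\in G(\A)$ with $y_i=g_iu_i\in U(k)$ and
\begin{equation}\label{eq:bad}
|\Pi(y_i,g_i)-\Phi(g_i)|>\varepsilon/|\pi_1(H)|.
\end{equation}
We pass to a subsequence on which $g_i$ has constant image in $C_K$. Multiplying $y_i$ and $g_i$ on the left by an element of $G(k)$ does not affect \eqref{eq:bad}. We may thus assume that $g_i=\tilde g_ig_0\kappa_i$, with $\tilde g_i\in\wt G(\A)$, $\kappa_i\in K$ and $g_0$ fixed.

Let $L_i$ be the identity component of the preimage of $H_{y_i}$ in $\wt G$. Its centralizer is finite. It is quasi-split over $k_v$, because $y_i\in G(k_v)x_0$. So Prop.~\ref{A:GO} applies, and along a subsequence the measures on the orbits $[\wt L_i]\tilde g_i$ converge to a probability measure on $[\wt G]$. Let $M_1\subset\wt G$, $\gamma_i$ and $h_i$ be as in that proposition, and let $M$ be the image of $M_1$ in $G$.

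If $M\neq G$, then for large $i$
\[(\gamma_ih_i\tilde g_i)\,g_0\kappa_i\,u_i=\gamma_ih_iy_i=\gamma_iy_i\in Z_M.\]
As $\gamma_ih_i\tilde g_i$ converges, the $u_i$ stay in one exceptional set, contrary to their choice. Hence $M=G$, and the limit is the invariant measure. Testing it against the bounded continuous function $\tilde g\mapsto F(\tilde gg_0)$ gives $\Pi(y_i,g_i)\to\Phi(g_0)=\Phi(g_i)$. This contradicts \eqref{eq:bad}.
\end{proof}

\begin{proposition}\label{prop:negligible}
If $\Omega$ is rigid, then $\mu_B(E)=o(\Lambda(B))$ for every exceptional set $E$.
\end{proposition}

\begin{proof}
Let $E=C\cdot Z_M$. Over $\bar k$, the connected semisimple subgroups of $M$ fall into finitely many conjugacy classes (Prop.~\ref{A:luna}). Each such subgroup is the stabilizer of at most $|N_G(H)/H|$ points. So $Z_M$ lies in finitely many $M(\bar k)$-orbits. It suffices to treat the set $Z$ of points of $Z_M$ in the orbit of a single $y_1\in Z_M$.

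Since $H_{y_1}\subset M\neq G$, the variety $G/M$ is affine of positive dimension, and $gy_1\mapsto gM$ maps $U$ onto it. Let $\psi\in k[U]$ be the pull-back of a nonconstant function on $G/M$. Then
\[\psi(gy)=\psi(gy_1)\quad\text{for all}\ g\in G\ \text{and}\ y\in Z.\]
The right side is one fixed regular function of $g$. As $C$ is compact, there is a finite set $S$ such that $\psi(u_v)\in\Ov$ for all $u\in C\cdot Z$ and all $v\notin S$. By rigidity, $\psi$ has a pole along some $D_\alpha$ with $\alpha\in J$. The result follows from Prop.~\ref{prop:volume}(3).
\end{proof}

\section{\texorpdfstring{Asymptotic formula for $N(B)$}{Asymptotic formula for N(B)}}\label{sec:count}

\subsection{The rigid case}
Fix $f$ and let $\varepsilon>0$. By \eqref{eq:tame} we can choose a place $v$, as in Prop.~\ref{prop:pointwise}, with $P_v(U(\Ov))\geq1-\varepsilon$. Let $E$ be the corresponding exceptional set. By Props.~\ref{prop:volume}(2) and~\ref{prop:negligible}, the points with $u_v\notin U(\Ov)$ or $u\in E$ carry a proportion at most $\varepsilon+o(1)$ of $\mu_B$. On them $|S_f-\delta_K|\ll_f1$, by Prop.~\ref{prop:domination}, and elsewhere $|S_f-\delta_K|\leq\varepsilon$. Since $\varepsilon$ is arbitrary, Prop.~\ref{prop:mainterm} gives
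\begin{equation}\label{eq:smoothed}
\int S_f\,d\mu_B=\int\delta_K\,d\mu_B+o(\Lambda(B))\sim c\,\Lambda(B).
\end{equation}
The support of $f$ lies in $G(k_\infty)^\circ K$, which preserves $\Omega$. Given $t>1$, by \eqref{eq:round} we can choose $f$ so that its support changes heights by a factor between $t^{-1}$ and $t$. Then \eqref{eq:smooth} yields
\[\int S_f\,d\mu_{B/t}\leq N(B)\leq\int S_f\,d\mu_{tB}.\]
We apply \eqref{eq:smoothed} and let $t\to1$. This proves {\bf(C)}, and Theorem~\ref{thm:main} for rigid $\Omega$.

We record a consequence of \eqref{eq:smooth} and Prop.~\ref{prop:domination} that does not need rigidity. Choose $f$ as above for $t=2$. For every Borel set $W\subset U(\A)$,
\begin{equation}\label{eq:tail}
\#\{x\in U(k)\cap\Omega:\ \Ht(x)\leq B,\ x\notin(\supp f)W\}\ll_f\mu_{2B}(\Omega\smallsetminus W).
\end{equation}

\subsection{The general case}

\begin{lemma}\label{lem:modify}
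Let $X'\to X$ be a morphism of snc compactifications extending the identity of $U$. For the pulled back height, $\Omega$ is admissible on $X'$, with the same $a$, $m_\alpha$ and $\theta$. The components indexed by $J$ are replaced by their strict transforms.
\end{lemma}

\begin{proof}
For a boundary component $D'$ of $X'$, let $\boldsymbol\nu_{D'}\in\Z_{\geq0}^I$ be the vector of its multiplicities in the pull-backs of the $D_\alpha$. This vector is nonzero. Let $A_{D'}\geq0$ be the log discrepancy of $D'$ for the pair $(X,\sum D_\alpha)$. Comparing the divisors of $\omega$ on $X$ and on $X'$ gives
\[y_{D'}(a)=A_{D'}+\boldsymbol\nu_{D'}\cdot\by(a)>0.\]
For almost all $v$, a point with multiplicities $\bn'$ on $X'$ has multiplicities $\bn=\sum n'_{D'}\boldsymbol\nu_{D'}$ on $X$. So we take $\fM'$ to be the preimage of $\fM$ under this linear map. For nonzero $\bn'\in\fM'$ we have $\bn'\cdot\by'(a)\geq\bn\cdot\by(a)\geq1$. Suppose that equality holds throughout. Then $\bn=m_\alpha\be_\alpha$ with $\alpha\in J$, and each $D'$ in the support of $\bn'$ has $A_{D'}=0$ and has image meeting $D_\alpha^\circ$. The boundary is smooth along $D_\alpha^\circ$, so the only such $D'$ is the strict transform of $D_\alpha$.
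\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $d$, and may assume that $\Omega$ is not rigid. Let $\psi\in k[U]$ be nonconstant, with no pole along the $D_\alpha$ for $\alpha\in J$. Let $M$ be the identity component of the stabilizer of $\iota_\psi(x_0)$. Then $H\subset M\neq G$. Put $Q=G/M$, and let $\pi:U\to Q$ be the projection. The affine variety $Q$ is finite over the closed orbit $\iota_\psi(U)$. Hence $k[Q]$ is integral over the algebra generated by the translates of $\psi$, and no element of $k[Q]$ has a pole along $D_\alpha$ for $\alpha\in J$.

By equivariant resolution of singularities and Lemma~\ref{lem:modify}, we may assume that $\pi$ extends to a morphism from $X$ to an equivariant projective closure of $Q$. We have just seen that $\pi(D_\alpha^\circ)\subset Q$ for $\alpha\in J$. It follows that
\begin{equation}\label{eq:integral}
\pi(u)\in Q(\Ov)\quad\text{for almost all $v$ and all tame $u\in\Omega_v$.}
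\end{equation}

\emph{The fibres.} Let $z=\pi(y)$ with $y\in U(k)\cap\Omega$, and let $M_z$ be the stabilizer of $z$. The fibre $U_z$ is $M_z/H_y$, and $H_y$ is irreducible in the connected semisimple group $M_z$. The action map
\begin{equation}\label{eq:torsor}
G\times X_z\longrightarrow\pi^{-1}(Q)\subset X
\end{equation}
is a torsor under $M_z$, so it is smooth with geometrically connected fibres. Thus $X_z$ is an snc compactification of $U_z$. Its boundary components are the intersections with $X_z$ of those $D_\alpha$ that dominate $Q$. These include all $\alpha\in J$, and so $0<\dim U_z<d$.

The numbers $\lambda_\alpha$ do not change on restriction to $X_z$. Neither do the $\kappa_\alpha$, because $\pi$ is smooth over $Q$, and the quotient of $\omega$ by an invariant volume form on $Q$ restricts to an invariant volume form on $U_z$. Invariant Brauer classes restrict to invariant classes. So the sets $\Omega_v\cap U_z(k_v)$ are admissible, with the same $a$, $J$ and $m_\alpha$.

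They also have the same $\theta$. Indeed, taking residues in Lemma~\ref{lem:invariant} gives $\rho^*\partial_\alpha b=p_2^*\partial_\alpha b$ on $G\times D_\alpha^\circ$. If $\alpha\in J$ and $m_\alpha\partial_\alpha b$ vanishes on $D_\alpha^\circ\cap X_z$, then its pull-back under \eqref{eq:torsor} vanishes. It is therefore zero, since that map has geometrically connected fibres. By induction, the contribution of $U_z$ to $N(B)$ is asymptotic to $c_z\Lambda(B)$, with $c_z>0$.

\emph{The sum over the fibres.} Let $\varepsilon>0$. By \eqref{eq:tame} and \eqref{eq:integral}, there are compact sets $R_v\subset Q(k_v)$, equal to $Q(\Ov)$ for almost all $v$, such that $\prod_vP_v(\Omega_v\cap\pi^{-1}R_v)\geq1-\varepsilon$. Put $R=\prod_vR_v$. We apply \eqref{eq:tail} with $W=\pi^{-1}R$, and then Prop.~\ref{prop:volume}. The points with $\pi(x)\notin(\supp f)R$ contribute $O_f((\varepsilon+o(1))\Lambda(B))$ to $N(B)$. The remaining points lie in finitely many fibres, because $Q(k)$ is closed and discrete in $Q(\A)$. Since $f$ does not depend on $\varepsilon$, the series $c=\sum_zc_z$ converges, and $N(B)\sim c\,\Lambda(B)$.
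\end{proof}

\section{Campana points}

\begin{proof}[Proof of Theorem~\ref{thm:campana}]
For $v\notin S_0$ let $\Omega_v$ be given by the Campana condition, and for $v\in S_0$ let $\Omega_v=U(k_v)$. The intersection multiplicity with $D_\alpha$ in the given model is the logarithm, to base $q_v$, of a local height for $D_\alpha$. As in Section~\ref{sec:prelim}, it is invariant under an open subgroup of $G(k_v)$. For almost all $v$ these multiplicities agree with $\bn_v$. We take $\sB=0$, and let $\fM$ consist of the vectors with each $n_\alpha$ either $0$ or at least $m_\alpha$.

The class $tL+K_X+\Delta$ equals $\sum(y_\alpha(t)-1/m_\alpha)D_\alpha$. By Lemma~\ref{lem:boundary}(2), we have $y_\alpha(a_L)\geq1/m_\alpha$ for all $\alpha$, and the set $J$ on which equality holds has $b_L\geq1$ elements. For nonzero $\bn\in\fM$,
\[\bn\cdot\by(a_L)\geq\sum_\alpha\frac{n_\alpha}{m_\alpha}\geq1,\]
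with equality throughout exactly when $\bn=m_\alpha\be_\alpha$ and $\alpha\in J$. So $\Omega$ is admissible, with $a=a_L$ and $\theta=b_L$, and Theorem~\ref{thm:main} applies. The adjoint divisor has support $\bigcup_{\alpha\notin J}D_\alpha$. Hence it is rigid exactly when $\Omega$ is.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:full}]
Let $U$ be the space of smooth quadrics in $\mathbb P^{r-1}_\Q$. Since $r$ is odd, $U=\PGL_r/\mathrm{SO}_r$, and the stabilizer is connected and irreducible. Let $X$ be the variety of complete quadrics \cite{Vain}, and let $L$ be the pull-back of $\mathcal O(1)$, with the usual height. For $1\leq j\leq r-1$, the boundary component $D_j$ arises from blowing up the locus of corank $j$. This locus has codimension $j(j+1)/2$, and the determinant vanishes on it to order $j$. Hence
\[\lambda_j=\frac jr,\qquad\kappa_j=\frac{j(r+1)}2-\frac{j(j+1)}2+1.\]
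At $a=r(r-1)/2+r/m$ this gives $y_j(a)=j(j-1)/2+j/m$.

Let $\Omega_p$ consist of the points represented by a primitive matrix over $\Z_p$ whose determinant has valuation $0$ or at least $m$. This set is stable under $\PGL_r(\Z_p)$. We impose no condition at infinity. The set $\fM$ consists of the $\bn$ for which $\sum jn_j$ is $0$ or at least $m$. For nonzero $\bn\in\fM$ we have $\bn\cdot\by(a)\geq1$, with equality only for $\bn=m\be_1$. The identity matrix lies in $\Omega$, so Theorem~\ref{thm:main} applies with $\theta=1$. Each point corresponds to two primitive matrices.
\end{proof}

\section{Zero loci of Brauer classes}

\begin{proof}[Proof of Theorem~\ref{thm:serre}]
Let $\Omega_v$ be the set on which all $b\in\sB$ vanish. It is stable under an open subgroup of $G(k_v)$, by Lemma~\ref{lem:invariant}. The Hasse principle for $\Br k$ gives $U(k)\cap\Omega=U(k)_\sB$.

Since $U$ is affine, the boundary of $X$ is a divisor. As in Lemma~\ref{lem:boundary}(2), it has $\operatorname{rank}\Pic X$ components. Choose an snc compactification $X'$ with a morphism to $X$, let $L$ be the pull-back of $-K_X$, and let $\fM$ consist of all vectors. On $X'$, the number $y_\alpha(1)-1$ is the order of the Jacobian of $X'\to X$ along $D_\alpha$. It is $0$ for the strict transforms of the boundary components of $X$, and is positive for the exceptional divisors. So $\Omega$ is admissible with $a=1$. The set $J$ indexes the boundary components of $X$, all $m_\alpha$ equal $1$, and
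\[\theta=\sum_D\frac1{|\partial_D\sB|}=\operatorname{rank}\Pic X-\sum_D\Big(1-\frac1{|\partial_D\sB|}\Big).\]
A function without poles on $X$ is constant, so $\Omega$ is rigid. The result follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conics}]
Take $X=\mathbb P^5$ and $U=\PGL_3/\mathrm{SO}_3$, and let $\sB$ be generated by the class of the universal conic. The family becomes constant over $\PGL_3$, so this class is invariant. The only boundary component is the determinantal cubic. The residue there has order $2$, since the two lines of the generic singular conic are conjugate. Finally, the anticanonical height is the sixth power of the usual one.
\end{proof}

\appendix
\section{Results quoted from the literature}

For a connected semisimple $k$-group $M$, let $\Br_\omega M\subset\Br_eM$ be the subgroup of classes that vanish over every $k_v$. Let $\ker^1(M)$ be the set of classes of $M$-torsors that have points over every $k_v$.

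\begin{proposition}[\cite{Luna,Rich}]\label{A:luna}
Over $\bar k$ the following hold.
\begin{enumerate}
\item If $H\subset G$ are reductive and $N_G(H)/H$ is finite, then the orbit of an $H$-fixed vector in a finite dimensional $G$-module is closed.
\item A linear algebraic group has finitely many conjugacy classes of connected semisimple subgroups.
\end{enumerate}
\end{proposition}

\begin{proposition}[{\cite[Prop.~6.10]{Sansuc}, \cite[Thm.~2.8]{BD}}]\label{A:sequence}
For a torsor $Y\to Z$ under a connected linear group $H$, with $Z$ smooth, there is a functorial exact sequence $\Pic H\to\Br Z\to\Br Y$. For $U=G/H$ as in this paper, it extends to an exact sequence
\[0\to\Pic U\to\Pic G\to\Pic H\to\Br_GU/\Br k\to\Br_eG\to\Br_eH.\]
The last two maps are $b\mapsto\beta_b$ and restriction.
\end{proposition}

\begin{proposition}[{\cite[\S6]{Sansuc}, \cite[Thm.~2.9]{LTT}}]\label{A:characters}
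Let $M$ be connected and semisimple. Each $\beta\in\Br_eM$ is additive: its pull-back under the group law is $p_1^*\beta+p_2^*\beta$. The formula $\chi_\beta(g)=e(\sum_v\inv_v\beta(g_v))$ defines a continuous character of $M(\A)$, trivial on $M(k)M^+$. Every such character arises in this way, and $\chi_\beta=1$ exactly when $\beta\in\Br_\omega M$.
\end{proposition}

If $T$ is a right $M$-torsor and $\beta\in\Br_eM$, there is an algebraic class $\beta_T$ on $T$, unique up to constants, with $\beta_T(th)=\beta_T(t)+\beta(h)$ on $T\times M$. For $\beta\in\Br_\omega M$ and $T\in\ker^1(M)$ put $\langle\beta,T\rangle=\sum_v\inv_v\beta_T(t_v)$, where $t$ is any adelic point of $T$.

\begin{proposition}[{\cite[Thms.~8.5 and 10.1]{Sansuc}}]\label{A:duality}
The group $\Br_\omega M$ is finite, and this pairing gives a bijection $\ker^1(M)\to\operatorname{Hom}(\Br_\omega M,\Q/\Z)$, functorial in $M$. Moreover
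\[\tau(M)\,|\ker^1(M)|=|\Pic M|\leq|\pi_1(M)|,\]
and $\tau(M)$ is unchanged by inner twisting.
\end{proposition}

This statement incorporates the Hasse principle for simply connected groups \cite[Ch.~6]{PR} and Weil's conjecture on Tamagawa numbers \cite{Kott}, whose proofs were completed after \cite{Sansuc}.

\begin{proposition}[{\cite[Thm.~1.4]{BD}}]\label{A:BD}
Let $S$ be a finite set of places, containing the infinite ones, away from which $\wt G$ has strong approximation. If $u\in U(\A)$ is orthogonal to $\Br_GU$, then $u$ lies in the closure of $\wt G(k_S)U(k)$. In particular the open orbit $G(\A)u$ contains a rational point.
\end{proposition}

\begin{proposition}[{\cite[Thm.~1.7]{GO}}]\label{A:GO}
Let $L_i$ be connected semisimple $k$-subgroups of the simply connected group $\wt G$, with anisotropic centralizers. Suppose that for some fixed place $v$, all $k_v$-simple factors of all the $L_i$ are isotropic. Let $\tilde g_i\in\wt G(\A)$, and let $\nu_i$ be the image in $[\wt G]$ of the invariant probability measure on $[\wt L_i]$ under $h\mapsto h\tilde g_i$. Then the sequence $\nu_i$ is tight. If it converges to $\nu$, then there are a connected $k$-subgroup $M_1\subset\wt G$ and elements $\gamma_i\in\wt G(k)$ and $h_i\in L_i^+$ such that
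\begin{enumerate}
\item $\gamma_iL_i\gamma_i^{-1}\subset M_1$ for all large $i$, and $\gamma_ih_i\tilde g_i$ converges in $\wt G(\A)$;
\item if $M_1=\wt G$, then $\nu$ is the invariant probability measure on $[\wt G]$.
\end{enumerate}
\end{proposition}

\begin{proposition}[{\cite{Delange}; see \cite[Ch.~II.7]{Ten}}]\label{A:tauber}
Let $\mu$ be a positive measure on $[t_0,\infty)$, where $t_0>0$, and let $a,\theta>0$. Suppose that $Z(s)=\int t^{-s}\,d\mu(t)$ converges for $\Re s>a$. Suppose also that it is a finite sum of terms $g_j(s)(s-a)^{-\theta_j}$, with $0\leq\theta_j\leq\theta$ and $g_j$ holomorphic on $\Re s\geq a$. Put $\ell=\lim_{s\to a^+}(s-a)^\theta Z(s)$. Then, as $B\to\infty$,
\[\mu([t_0,B])=\Big(\frac{\ell}{a\,\Gamma(\theta)}+o(1)\Big)B^a(\log B)^{\theta-1}.\]
\end{proposition}

{\footnotesize
\begin{thebibliography}{GGSW26}

\bibitem[BT98]{BT} V. Batyrev and Y. Tschinkel, \emph{Tamagawa numbers of polarized algebraic varieties}, Ast\'erisque 251 (1998).

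\bibitem[BD13]{BD} M. Borovoi and C. Demarche, \emph{Manin obstruction to strong approximation for homogeneous spaces}, Comment. Math. Helv. 88 (2013), 1--54.

\bibitem[BR95]{BR} M. Borovoi and Z. Rudnick, \emph{Hardy--Littlewood varieties and semisimple groups}, Invent. Math. 119 (1995).

\bibitem[BY21]{BY} T. Browning and S. Yamagishi, \emph{Arithmetic of higher-dimensional orbifolds and a mixed Waring problem}, Math. Z. 299 (2021).

\bibitem[CLT10]{CLT} A. Chambert-Loir and Y. Tschinkel, \emph{Igusa integrals and volume asymptotics in analytic and adelic geometry}, Confluentes Math. 2 (2010).

\bibitem[CLTT24]{CLTT} D. Chow, D. Loughran, R. Takloo-Bighash and S. Tanimoto, \emph{Campana points on wonderful compactifications}, arXiv:2403.14433.

\bibitem[CTS21]{CTS} J.-L. Colliot-Th\'el\`ene and A. Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem[Del54]{Delange} H. Delange, \emph{G\'en\'eralisation du th\'eor\`eme de Ikehara}, Ann. Sci. \'Ecole Norm. Sup. 71 (1954).

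\bibitem[DRS93]{DRS} W. Duke, Z. Rudnick and P. Sarnak, \emph{Density of integer points on affine homogeneous varieties}, Duke Math. J. 71 (1993).

\bibitem[EM93]{EM} A. Eskin and C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993).

\bibitem[EO06]{EO} A. Eskin and H. Oh, \emph{Representations of integers by an invariant polynomial and unipotent flows}, Duke Math. J. 135 (2006).

\bibitem[GGSW26]{GGSW} A. Gamburd, A. Ghosh, P. Sarnak and J. P. Whang, \emph{On indefinite integral ternary quadratic forms}, arXiv preprint, March 2026.

\bibitem[GO11]{GO} A. Gorodnik and H. Oh, \emph{Rational points on homogeneous varieties and equidistribution of adelic periods}, with an appendix by M. Borovoi, Geom. Funct. Anal. 21 (2011).

\bibitem[Guo95]{Guo} C. R. Guo, \emph{On solvability of ternary quadratic forms}, Proc. London Math. Soc. 70 (1995).

\bibitem[Hoo07]{Hooley} C. Hooley, \emph{On ternary quadratic forms that represent zero. II}, J. Reine Angew. Math. 602 (2007).

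\bibitem[Ive76]{Iversen} B. Iversen, \emph{Brauer group of a linear algebraic group}, J. Algebra 42 (1976).

\bibitem[KW23]{KW} G. Kotsovolis and K. Woo, \emph{Prime number theorems for polynomials from homogeneous dynamics}, arXiv preprint, 2023.

\bibitem[Kot88]{Kott} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).

\bibitem[Lou18]{Lou} D. Loughran, \emph{The number of varieties in a family which contain a rational point}, J. Eur. Math. Soc. 20 (2018).

\bibitem[LRS22]{LRS} D. Loughran, N. Rome and E. Sofos, \emph{The leading constant for rational points in families}, arXiv:2210.13559.

\bibitem[LS16]{LS} D. Loughran and A. Smeets, \emph{Fibrations with few rational points}, Geom. Funct. Anal. 26 (2016).

\bibitem[LTT20]{LTT} D. Loughran, R. Takloo-Bighash and S. Tanimoto, \emph{Zero-loci of Brauer group elements on semi-simple algebraic groups}, J. Inst. Math. Jussieu 19 (2020); arXiv:1705.09244.

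\bibitem[Lun75]{Luna} D. Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. 29 (1975).

\bibitem[PS24]{PS} M. Pieropan and D. Schindler, \emph{Hyperbola method on toric varieties}, J. \'Ec. polytech. Math. 11 (2024).

\bibitem[PSTV21]{PSTV} M. Pieropan, A. Smeets, S. Tanimoto and A. V\'arilly-Alvarado, \emph{Campana points of bounded height on vector group compactifications}, Proc. London Math. Soc. 123 (2021).

\bibitem[PR94]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Ric67]{Rich} R. W. Richardson, \emph{A rigidity theorem for subalgebras of Lie and associative algebras}, Illinois J. Math. 11 (1967).

\bibitem[San81]{Sansuc} J.-J. Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. 327 (1981).

\bibitem[Ser90]{Serre} J.-P. Serre, \emph{Sp\'ecialisation des \'el\'ements de $\Br_2(\Q(T_1,\dots,T_n))$}, C. R. Acad. Sci. Paris 311 (1990).

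\bibitem[Shu22]{Shute} A. Shute, \emph{On the leading constant in the Manin-type conjecture for Campana points}, Acta Arith. 204 (2022).

\bibitem[Sof26]{Sofos} E. Sofos, \emph{Serre's problem on statistics of Brauer symbols}, arXiv:2609.13142.

\bibitem[TTT26]{TTT} R. Takloo-Bighash, S. Tanimoto and Y. Tschinkel, \emph{Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}, arXiv:2612.37749.

\bibitem[Ten15]{Ten} G. Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, third edition, Amer. Math. Soc., 2015.

\bibitem[Vai82]{Vain} I. Vainsencher, \emph{Schubert calculus for complete quadrics}, in Enumerative geometry and classical algebraic geometry, Progr. Math. 24, Birkh\"auser, 1982.

\bibitem[WX16]{WX} D. Wei and F. Xu, \emph{Counting integral points in certain homogeneous spaces}, J. Algebra 448 (2016).

\bibitem[Wei82]{Weil} A. Weil, \emph{Adeles and algebraic groups}, Progr. Math. 23, Birkh\"auser, 1982.

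\bibitem[Xia22]{Xiao} H. Xiao, \emph{Campana points on biequivariant compactifications of the Heisenberg group}, Eur. J. Math. 8 (2022).

\end{thebibliography}}

\end{document}
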